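\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\al=\alpha \let\om=\omega \let\pa=\partial \let\na=\nabla
\let\ep=\epsilon \let\la=\lambda \let\f=\frac
\def\R{\mathbb R}\def\bP{\mathbb P}\def\bE{\mathbb E}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cN{\mathcal N}\def\cW{\mathcal W}\def\cX{\mathcal X}
\def\one{\mathbf 1}\def\st{\mathsf s}\def\nn{\mathsf n}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lifetime of a Burgers vortex in a biaxial strain]{Enhanced dissipation and the lifetime of a Burgers vortex in a biaxial strain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
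We prove that a Burgers vortex of large circulation Reynolds number $\al$, placed in a straining flow with two positive principal rates, survives for a time $e^{(V+o(1))\al}$ and is then destroyed. This confirms the exponentially long survival predicted by Moffatt, Kida and Ohkitani, and justifies their expansion of the vortex profile on the same time scale. The constant $V$ is the value of an explicit variational problem. We compute its limit for strong strain, and find that the exponent proposed by Prochazka and Pullin is the first term of a positive series. The proof combines the enhanced dissipation given by the wave operator method with large deviation estimates for the vorticity which leaves the core.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a straight viscous vortex in a linear straining flow of $\R^3$. We use units in which the viscosity and the strain rate along the vortex are equal to one. The velocity is $(u(t,x)-Bx,\,x_3)$ with $x=(x_1,x_2)\in\R^2$, and the Navier-Stokes equations reduce to an equation for $\om=\pa_1u_2-\pa_2u_1$:
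\begin{equation}\label{eq:NS}
\left\{
\begin{array}{l}
\pa_t\om+u\cdot\na\om=\Delta\om+\na\cdot(Bx\,\om),\\
u=K*\om,\\
\om|_{t=0}=\om_0.
\end{array}\right.
\end{equation}
Here
\[
K(x)=\f{x^\perp}{2\pi|x|^2},\qquad x^\perp=(-x_2,x_1),\qquad B=\f12\,\mathrm{diag}(1+\la,\,1-\la),
\]
and $\la\ge0$ measures the asymmetry of the strain. The problem is globally well-posed in $L^1\cap L^\infty$. The integral $\al=\int\om\,dx$ is conserved, and it is called the circulation Reynolds number.

When $\la=0$, a steady solution is the Burgers vortex $\om=\al G$, $u=\al v^G$ \cite{Bu}, where
\[
G(x)=\f1{4\pi}e^{-|x|^2/4},\qquad v^G(x)=\f{x^\perp}{2\pi|x|^2}\big(1-e^{-|x|^2/4}\big).
\]
It is the standard model for the vortex tubes of turbulent flows, and it attracts all integrable solutions of \eqref{eq:NS} with the same circulation \cite{GW1}. For $0<\la<1$, the strain still compresses both directions of the plane. Steady asymmetric vortices were computed by Robinson and Saffman \cite{RS}. They were constructed by Gallay and Wayne \cite{GW2} for small $\la$, and by Maekawa \cite{Ma1} for all $\la<1$. We refer to \cite{GM} for their stability theory.

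For $\la>1$, the strain is called biaxial. This case is important for turbulence, where two of the principal strain rates are usually positive \cite{AKKG}, and it is excluded from the rigorous works above. The strain now carries vorticity to infinity along the $x_2$ axis, so one has to study a transient state instead of a steady one. Moffatt, Kida and Ohkitani \cite{MKO} derived the formal expansion
\begin{equation}\label{eq:MKO}
\om\approx\al G+\la w_\infty\qquad(\al\to\infty),
\end{equation}
where $w_\infty$ is a fixed elliptical correction, recalled in section 5. They predicted that this state survives for an exponentially long time in a biaxial strain. Using asymptotic and numerical methods, Prochazka and Pullin \cite{PP} concluded that the vortex decays only by leakage from a cat's-eye region. For $1\ll\la\ll\al$, the leakage rate that they proposed is, up to an algebraic factor,
\begin{equation}\label{eq:PP}
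\exp\Big(-\f{\al}{4\pi e\la}\Big).
\end{equation}
To our knowledge, these predictions have not been treated rigorously. For planar flows without stretching, the persistence of Gaussian vortices under an external or mutual strain has recently been proved on long time intervals \cite{DG,DoG,DD,DT}. Those results do not identify the time at which a vortex is destroyed.

To state our results, we fix $\la>1$ and put
\begin{equation}\label{eq:b}
\beta=\f{\la-1}2,\qquad b(y)=\f{y^\perp}{2\pi|y|^2}-By,\qquad \cE=\{y:\beta y_2^2\ge1\}.
\end{equation}
The field $b$ is the flow seen at the distance $\sqrt\al$ from the vortex. A \emph{path} is an $H^1$ map $\gamma:[0,T]\to\R^2\setminus\{0\}$ of any finite duration $T$. We define
\begin{equation}\label{eq:V}
\begin{gathered}
\cA(\gamma)=\f14\int_0^T|\dot\gamma-b(\gamma)|^2dt,\\
V_\eta=\inf\big\{\cA(\gamma):|\gamma(0)|\le\eta,\ \gamma(T)\in\cE\big\},\qquad V=V(\la)=\sup_{\eta>0}V_\eta.
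\end{gathered}
\end{equation}
We will see that $0<V<\infty$. The first theorem gives the lifetime of the vortex.

\begin{theorem}\label{thm:life}
Let $\la>1$, $0\le\sigma<\f1{12}$ and $\ep>0$. There exist $C=C(\la,\sigma)$ and $\al_0=\al_0(\la,\sigma,\ep)$ with the following property. If $\al\ge\al_0$ and
\begin{equation}\label{eq:data}
\int_{\R^2}\om_0\,dx=\al,\qquad|\om_0(x)-\al G(x)|\le\al^\sigma e^{-|x|^2/5},
\end{equation}
then the solution of \eqref{eq:NS} satisfies:
\begin{itemize}
\item[1.] there is a continuous curve $z(t)$ such that, for $0\le t\le e^{(V-\ep)\al}$,
\begin{align*}
&\|\om(t,\cdot+z(t))-\al G-\la w_\infty\|_{L^1}\le C\big(\al^\sigma e^{-t/10}+\al^{-1/12}\big),\\
&\|u(t,\cdot+z(t))-\al v^G\|_{L^\infty}\le\al^{1/12};
\end{align*}
\item[2.] for all $t\ge e^{(V+\ep)\al}$,
\[
\|u(t)\|_{L^\infty}\le\ep\al,\qquad\sup_{x_0\in\R^2}\int_{|x-x_0|\le\al^5}|\om(t,x)|\,dx\le\ep\al.
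\]
\end{itemize}
\end{theorem}

\begin{remark}
If $T_\al$ is the first time at which the maximal speed $\|u(t)\|_{L^\infty}$ has fallen to half of its initial value, the theorem gives $\al^{-1}\log T_\al\to V(\la)$. The data need have no sign and no symmetry, and the perturbation may be large. The choice $\om_0=\al G$ is allowed.
\end{remark}

The second theorem gives the constant $V$ for a strong strain.

\begin{theorem}\label{thm:limit}
Let $b_j=\f{(2j+1)^{j-1}}{2^jj!}$. Then
\[
\lim_{\la\to\infty}\la V(\la)=\f1{4\pi e}\sum_{j\ge0}b_j^2e^{-2j}=\f1{4\pi e}\Big(1+\f1{4e^2}+\f{25}{64e^4}+\cdots\Big).
\]
\end{theorem}

\begin{remark}
The first term is the exponent in \eqref{eq:PP}, while the sum in parentheses is about $1.047$. Thus, if $\la$ is large and fixed and $\al\to\infty$, the vortex lives longer than \eqref{eq:PP} suggests, by an exponentially large factor.
\end{remark}

Our starting point is the work of Wei, Zhang and Zhao \cite{WZZ} on the metastability of the Kolmogorov flow. They remove the nonlocal part of the linearized operator by a wave operator, so that the modes moved by the flow are dissipated as fast as a passive scalar. They express this by space-time estimates and close the nonlinear problem on one time interval. Then they fit the amplitude and the phase of the reference flow again, and restart. We apply this scheme to the core of the vortex. The linear input is the bound of Li, Wei and Zhang \cite{LWZ}, where the wave operator method was introduced. We quote that bound and do not prove it again. It was applied to the nonlinear problem with $\la=0$ by Gallay \cite{Ga}.

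The new difficulty is that the solution does not stay bounded in any space with a Gaussian weight, while the iteration has to be repeated exponentially many times, until most of the circulation has left the core. We control the escaped vorticity by the large deviation method of Freidlin and Wentzell \cite{FW}, from which the form of \eqref{eq:V} is taken. Their exit theorems do not apply directly, because our drift depends on the solution and becomes singular in the limit.

\begin{remark}
The theorem concerns solutions which do not depend on $x_3$. We do not determine the prefactor of the lifetime, and we have not tried to optimize the exponent $\f1{12}$.
\end{remark}

\section{Sketch of the proof}

We fix $\sigma<\sigma_1<\sigma_2<\f1{12}$ and $\kappa\in(0,\f12]$, and we put
\[
R_1=\al^{\sigma_1},\qquad R=\al^{\sigma_2},\qquad\ell=\al^5,\qquad D_r=\{|x|\le r\}.
\]
The core is the part of the vorticity within the distance $R$ of a moving center. We follow it as long as its circulation $a$ is at least $\kappa\al$. The rest of the vorticity is measured by its mass in horizontal strips:
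\[
[g]=\sup_{c\in\R}\int_{|x_2-c|\le\ell}|g|\,dx.
\]
This quantity can stay small even after most of the circulation has escaped, since the strain spreads the escaped vorticity along the $x_2$ axis.

\subsection{The core}
In the core, the asymmetric strain is a velocity of size $R$. It exchanges no energy between radial functions, so its contribution to the energy identity always contains a nonradial factor. Enhanced dissipation gains $\al^{-1/6}$ on this factor, and $R^2\al^{-1/6}\to0$. In section 5, we deduce that the velocity stays within $R_1$ of a translate of $av^G$ for one unit of time, provided that the vorticity outside the core is at most $e^{-R^2/6}$ in the norm $[\,\cdot\,]$.

\subsection{The leakage}
Conversely, if the velocity is within $O(R_1)$ of a translate of $av^G$, then $|\om|$ is dominated by the density of a diffusing particle. On the scale $\sqrt a$, this particle follows $b$ with a noise of size $a^{-1/2}$. We study $b$ in section 3. In section 4, we recover the bound $e^{-R^2/6}$ uniformly in time, and we find the escape time of the particle. The two implications are combined by induction in section 6. Theorem \ref{thm:limit} is proved in section 7.

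In sections 3--6, the constants $C,c$ may depend on $\la,\kappa$ and the exponents above, but not on $\al$, on time or on the data. We always assume that $\al$ is large, depending also on $\ep$. A quantity is called \emph{negligible} if it is $O(\al^{-N})$ for every $N$.

\section{The limiting flow}

The following proposition contains what we need to know about the action.

\begin{proposition}\label{prop:path}
We have $0<V<\infty$. Moreover:
\begin{itemize}
\item[1.] Let $\ep,\eta,N>0$. From every point of $\R^2\setminus\{0\}$, there is a path of action at most $\ep$ to $\{|y|<\eta\}\cup\{|y_2|>N\}$, and a path of action at most $V+\ep$ to $\{|y_2|>N\}$.
\item[2.] Let $0<\ep<V$. For every small $\eta>0$ there is $T$ such that no path of duration $T$ satisfies $|\gamma(0)|=\eta$, $\min|\gamma|\ge\eta/2$ and $\cA(\gamma)\le V-\ep$.
\end{itemize}
\end{proposition}

The proof rests on two lemmas.

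\begin{lemma}\label{lem:basic}
Any two points of $D_r\setminus\{0\}$ are joined by a path of action at most $Cr^2$. If $U$ is a $C^1$ function and $b\cdot\na U+|\na U|^2\le0$ along a path $\gamma$, then
\begin{equation}\label{eq:sub}
\cA(\gamma)\ge U(\gamma(T))-U(\gamma(0)).
\end{equation}
\end{lemma}

\begin{proof}
During one unit of time, let $|\gamma|$ vary linearly, and let the polar angle have the speed $(2\pi|\gamma|^2)^{-1}+k$. We choose $k\in[0,2\pi]$ so as to reach the required angle. Then $|\dot\gamma-b(\gamma)|\le Cr$. The second statement follows from
\[
\f14|\dot\gamma-b|^2\ge(\dot\gamma-b)\cdot\na U-|\na U|^2\ge\f d{dt}U(\gamma).\qedhere
\]
\end{proof}

We note that
\begin{equation}\label{eq:yb}
y_1b_1(y)\le\f1{4\pi}-y_1^2,\qquad y_2b_2(y)\ge\beta y_2^2-\f1{4\pi},\qquad|y\cdot b(y)|\le\la|y|^2.
\end{equation}
So the forward orbits of $b$ are global in $\R^2\setminus\{0\}$, and $y_1$ is bounded along each of them. If an orbit meets $\cE$, then $|y_2|\to\infty$.

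\begin{lemma}\label{lem:phase}
For every $\ep>0$ there is an open set $\cN_\ep$, from each point of which a path of action at most $\ep$ leads to $\cE$, such that every forward orbit of $b$ either meets $\cE\cup\cN_\ep$ or comes arbitrarily close to the origin.
\end{lemma}

\begin{proof}
Since $B=\mathrm{diag}(1+\beta,-\beta)$, the field $b$ has exactly two zeros $\pm y^*$, where $y_2^*>0$ and
\[
(2\pi|y^*|^2)^{-1}=\sqrt{\beta(1+\beta)},\qquad-y_1^*/y_2^*=q_*:=\sqrt{\beta/(1+\beta)}<1.
\]
In the half plane $y_2>0$ we put $q=-y_1/y_2$. The equation $\dot y=b(y)$ becomes
\[
\dot q=\f1{2\pi y_2^2}-\la q,\qquad\f12\f d{dt}y_2^2=\beta y_2^2-\f q{2\pi(1+q^2)}.
\]
Consider the region $\{y_2>y_2^*,\ |q|\le q_*\}$. There $\f12\f d{dt}y_2^2\ge\beta(y_2^2-(y_2^*)^2)$, while $\dot q<0$ for $q=q_*$ and $\dot q>0$ for $q=-q_*$. Hence the region is forward invariant, and its orbits reach $\cE$. Its closure contains $y^*$. Two points within a small distance $\delta$ of $y^*$ are joined, in unit time, by a segment of action at most $C\delta^2$. Since $b$ is odd, a small neighborhood $\cN_\ep$ of $\{\pm y^*\}$ has the first property.

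The flux of $y^\perp/|y|^2=\na^\perp\log|y|$ through a closed curve vanishes, and $\mathrm{tr}\,B=1$. So the outward flux of $b$ through a simple closed curve is minus the enclosed area, and $b$ has no periodic orbit. An orbit which avoids $\cE$ and a neighborhood of the origin stays in a compact subset of $\R^2\setminus\{0\}$, by \eqref{eq:yb}. By the Poincar\'e-Bendixson theorem it accumulates at a zero of $b$, so it meets $\cN_\ep$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:path}]
Lemma \ref{lem:basic} with $r=\beta^{-1/2}$ gives $V<\infty$. For $U=\theta|y|^2(1+2\pi\la y_1y_2)$, the terms in $y_1^2-y_2^2$ cancel, and
\[
b\cdot\na U+|\na U|^2=-(\theta-4\theta^2)|y|^2+O(|y|^4).
\]
We take $\theta=\f18$ and apply \eqref{eq:sub} up to the first exit from a small fixed disc. This gives $V>0$.

The first path in statement 1 is given by Lemma \ref{lem:phase} and \eqref{eq:yb}. For the second, we take $\eta$ so small that $C\eta^2\le\ep/3$, and we start with a path of the first kind of action at most $\ep/3$. If it ends in $D_\eta$, we join its endpoint by Lemma \ref{lem:basic} to the start of a path from $D_\eta$ to $\cE$ of action at most $V_\eta+\ep/3$. After that we follow the flow.

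For statement 2, let $\eta\le1$ be so small that $V_\eta>V-\ep/2$. A path as in the statement cannot meet $\cE\cup\cN_{\ep/2}$. By \eqref{eq:yb}, $\f d{dt}\gamma_1^2\le|\dot\gamma-b(\gamma)|^2$ whenever $|\gamma_1|\ge1$. So the path lies in the compact set
\[
\mathcal K=\big\{|y|\ge\eta/2,\ y_1^2\le1+4V,\ \beta y_2^2\le1\big\}\setminus\cN_{\ep/2}.
\]
Suppose that there are such paths of duration $j^2$ for all $j$. Each has a piece of duration $j$ and of action at most $V/j$. A subsequence of these pieces converges locally uniformly to a forward orbit of $b$ in $\mathcal K$. This orbit is bounded, so it does not meet $\cE$. This contradicts Lemma \ref{lem:phase}.
\end{proof}

\section{The vorticity as a passive scalar}

In this section, $\om$ is the solution in Theorem \ref{thm:life}, and we regard $u$ as given. The first equation of \eqref{eq:NS} is then linear and local. We denote its solution operator by $S(t,s)$.

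\subsection{Basic estimates}
Let $\cW$ be a planar Brownian motion, and let
\begin{equation}\label{eq:X}
dX=\big(u(t,X)-BX\big)dt+\sqrt2\,d\cW.
\end{equation}
If $X(s)$ has the density $g$, then $X(t)$ has the density $S(t,s)g$. Since $\na\cdot(u-Bx)=-1$, we have
\begin{equation}\label{eq:Nash}
\|S(t,s)\|_{L^p\to L^p}\le e^{(1-1/p)(t-s)},\qquad\|S(s+1,s)\|_{L^1\to L^\infty}\le C.
\end{equation}
The second bound comes from Nash's argument \cite{Na}, in which the drift enters only through its divergence. We put $\rho(t)=S(t,0)|\om_0|$ and $m=\|\om_0\|_{L^1}\le\al+C\al^\sigma$. Then, for all $t\ge0$,
\begin{equation}\label{eq:rough}
|\om(t)|\le\rho(t),\qquad\|\rho(t)\|_{L^1\cap L^\infty}+\|u(t)\|_{L^\infty}\le C\al.
\end{equation}
Here we used the standard inequality $\|K*g\|_{L^\infty}\le C\|g\|_{L^1}^{1/2}\|g\|_{L^\infty}^{1/2}$.

\begin{lemma}\label{lem:strip}
For $g\in L^1\cap L^\infty$, $t\ge s$ and $c\in\R$, we have
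\begin{align}
&\int_{|x_2-c|\le\ell}|S(t,s)g|\,dx\le\int_{|x_2-e^{-\beta(t-s)}c|\le2\ell}|g|\,dx+e^{-\al}\|g\|_{L^1},\label{eq:strip}\\
&\|K*g\|_{L^\infty}\le\f C\ell\|g\|_{L^1\cap L^\infty}+C\min\Big\{\|g\|_{L^\infty}^{1/2}[g]^{1/2},\ \sqrt{\log\al}\,\|g\|_{L^2}\Big\}.\label{eq:BS}
\end{align}
In particular, $[S(t,s)g]\le2[g]+e^{-\al}\|g\|_{L^1}$. The constants in \eqref{eq:rough} and \eqref{eq:BS} do not depend on $\kappa$.
\end{lemma}

\begin{proof}
For \eqref{eq:strip}, we may assume that $g$ is the density of $X(s)$. We have
\[
e^{-\beta(t-s)}X_2(t)-X_2(s)=\int_s^te^{-\beta(\tau-s)}u_2\,d\tau+\sqrt2\int_s^te^{-\beta(\tau-s)}d\cW_2.
\]
The first term is at most $C\al\le\ell/2$ in size. The second is Gaussian with variance at most $1/\beta$, so its size exceeds $\ell/2$ with probability at most $e^{-\al}$. This gives \eqref{eq:strip}.

In the integral defining $K*g(x)$, the region $|x-x'|>\ell$ contributes at most $C\ell^{-1}\|g\|_{L^1}$. To the remaining part we may apply the standard inequality above. We may also split it at $|x-x'|=1/\ell$ and use the Cauchy-Schwarz inequality on the annulus. This gives \eqref{eq:BS}.
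\end{proof}

\subsection{Estimates of the escaped vorticity}

\begin{definition}\label{def:adm}
A pair of Lipschitz functions $a:[0,T]\to\R$, $z:[0,T]\to\R^2$ is admissible if $|z(0)|\le1$, $\kappa\al/2\le a\le\al+R_1$, and, for almost every $t$, $|\dot a|\le1$ and $\|p(t)\|_{L^\infty}\le2R_1$, where
\[
p(t,x)=u(t,x+z(t))-a(t)v^G(x)-Bz(t)-\dot z(t).
\]
\end{definition}

\begin{proposition}\label{prop:out}
Let $0<\ep<\min\{V,1\}$. For $\al$ large, the following holds for every $T\ge0$ and every admissible pair on $[0,T]$, with $\rho^{\rm out}=\one_{|x-z(T)|>R}\,\rho(T)$:
\begin{itemize}
\item[1.] $[\rho^{\rm out}]\le e^{-R^2/6}$;
\item[2.] if $T\le e^{(V-\ep)\al}$ and $|a-\al|\le2$ on $[0,T]$, then $\|\rho^{\rm out}\|_{L^1}\le e^{-R^2/6}$;
\item[3.] if $T\ge e^{(V+\ep)\al}$, then $\|\rho(T)-\rho^{\rm out}\|_{L^1}\le1$.
\end{itemize}
\end{proposition}

Let $X(0)$ have the density $|\om_0|/m$, and let $Z=X-z$. Then $Z(t)$ has the density $\rho(t,\cdot+z(t))/m$ for $t\le T$, and by \eqref{eq:data},
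\begin{equation}\label{eq:Z}
dZ=\mathbf b(t,Z)dt+\sqrt2\,d\cW,\qquad\mathbf b=av^G-Bx+p,\qquad\bE e^{0.19|Z(0)|^2}\le C.
\end{equation}
We continue $Z$ to all times by setting $a=a(T)$ and $p=0$ for $t>T$. It is a strong Markov process with the generator $\cG=\Delta+\mathbf b\cdot\na$. We write $\bP_{s,x}$ for its law when $Z(s)=x$, and we put
\[
\varpi=\al^{-2}e^{-R^2/6}.
\]
We study $Z$ near the center, far from it, and in between.

\begin{lemma}\label{lem:near}
There is $\eta_0\in(0,1)$ such that the following holds with $r_0=\eta_0\sqrt\al$ and $T_1=e^{r_0^2/5}$. We have $\bP(|Z(t)|>R)\le\varpi$ for $t\le T_1$, and
\[
\bP_{s,x}(|Z(t)|>R)\le\varpi\qquad\text{for }|x|\le r_0,\quad\al\le t-s\le T_1.
\]
\end{lemma}

\begin{proof}
Let $\theta=0.18$ and $\Phi=\theta|x|^2(1+2\pi\la x_1x_2/a(t))$. If $\eta_0$ is small, then $0.17|x|^2\le\Phi\le0.19|x|^2$ in $D_{2r_0}$. In this disc,
\begin{align*}
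av^G\cdot\na\Phi&=\theta\la(1-e^{-|x|^2/4})(x_1^2-x_2^2),\\
-Bx\cdot\na\Phi+|\na\Phi|^2&=-(\theta-4\theta^2)|x|^2-\theta\la(x_1^2-x_2^2)+O(\eta_0^2|x|^2),
\end{align*}
and $|\pa_t\Phi|+|\Delta\Phi|+|p\cdot\na\Phi|\le C+CR_1|x|$. Since $\theta-4\theta^2>\f1{20}$, we get for small $\eta_0$ that
\[
(\pa_t+\cG)e^\Phi\le\Big(CR_1^2-\f{|x|^2}{25}\Big)e^\Phi\le-e^\Phi+e^{CR_1^2}\qquad\text{in }D_{2r_0}.
\]
Let $|x|\le r_0$, and let $\tau$ be the exit time from $D_{2r_0}$. It\^o's formula for $e^\Phi$ and for $e^{t+\Phi}$ gives
\begin{align*}
&\bP_{s,x}(\tau\le t)\le\big(e^{0.19r_0^2}+(t-s)e^{CR_1^2}\big)e^{-0.68r_0^2}\le(1+t-s)e^{-0.49r_0^2},\\
&\bP_{s,x}(|Z(t)|>R,\ t<\tau)\le\big(e^{0.19|x|^2-(t-s)}+e^{CR_1^2}\big)e^{-0.17R^2}.
\end{align*}
As $R_1\ll R\ll r_0$ and $0.17>\f16$, the second claim follows. For the first, we integrate these bounds with $s=0$ against the law of $Z(0)$, and we use \eqref{eq:Z}, which also gives $\bP(|Z(0)|>r_0)\le Ce^{-0.19r_0^2}$.
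\end{proof}

\begin{lemma}\label{lem:far}
Let $\cF=\{\beta x_2^2\ge9\al\}$ and $Q=\{x_1^2\le8(V+4)\al\}$. Then $\bP(Z(t)\notin Q)\le2e^{-(V+3)\al}$ for all $t$, and
\[
\bP_{s,x}(|Z_2(t)|\le5\ell)\le2e^{-\al}\qquad\text{for }x\in\cF,\quad t-s\ge\al^2.
\]
\end{lemma}

\begin{proof}
We have $|ax_iv_i^G|\le\al/(2\pi)$ for $i=1,2$. Hence $x_1\mathbf b_1\le\al-x_1^2/2$, and
\[
\cG e^{x_1^2/8}\le\Big(\f{1+\al}4-\f{x_1^2}{16}\Big)e^{x_1^2/8}\le-e^{x_1^2/8}+e^\al.
\]
So $\bE e^{Z_1(t)^2/8}\le2e^\al$, which gives the first claim.

In the region $\beta x_2^2\ge\al$ we have $x_2\mathbf b_2\ge\beta x_2^2/2$, and therefore
\[
\cG e^{-\beta x_2^2/8}\le0,\qquad\cG|x_2|^{-1}\le-\f\beta4|x_2|^{-1}.
\]
By the first inequality, a particle starting in $\cF$ ever leaves this region with probability at most $e^{-\al}$. By the second, the probability that it stays there up to the time $t$ and $|Z_2(t)|\le5\ell$ is at most $5\ell e^{-\beta(t-s)/4}\le e^{-\al}$.
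\end{proof}

In between, we rescale. Fix $s$, let $|\bar a-a(s)|\le2$, and put $Y=Z/\sqrt{\bar a}$ and $\nn=\sqrt{2/\bar a}\,\cW$. For $t-s$ bounded and $Y$ outside a fixed neighborhood of the origin,
\begin{equation}\label{eq:Y}
dY=\big(b(Y)+o(1)\big)dt+d\nn\qquad(\al\to\infty),
\end{equation}
where $o(1)$ is uniform with respect to $s$ and the admissible pair. We use Schilder's theorem in the form of \cite[Chapter 3, \S2]{FW}. On a fixed time interval, let $I(\psi)=\f14\int|\dot\psi|^2dt$ for $\psi(0)=0$. Then, for fixed $\psi$ with $I(\psi)<\infty$, fixed $A,\delta,\ep'>0$ and large $\bar a$,
\begin{equation}\label{eq:Sch}
\bP\big(\|\nn-\psi\|_{L^\infty}<\delta\big)\ge e^{-(I(\psi)+\ep')\bar a},\qquad
\bP\Big(\inf_{I(\psi)\le A}\|\nn-\psi\|_{L^\infty}\ge\delta\Big)\le e^{-(A-\ep')\bar a}.
\end{equation}

\begin{lemma}\label{lem:hit}
Let $0<\ep<1$. For $\al$ large and every $s\ge0$, each of the following events has probability at least $1-e^{-\al}$:
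\begin{itemize}
\item[(i)] $Z$ visits $D_{r_0}\cup\cF$ during $[s,s+e^{\ep\al}]$;
\item[(ii)] $Z$ visits $\cF$ during $[s,s+e^{(V+\ep)\al}]$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1.} We show that there is $T_2$, independent of $\al$, such that for all $s$ and $x\in Q$ the target is visited during $[s,s+T_2]$ with $\bP_{s,x}$-probability at least $\mu$. Here $\mu=e^{-\ep\al/2}$ in case (i), and $\mu=e^{-(V+\ep/2)\al}$ in case (ii).

We take $\bar a=a(s)$. In the variable $Y$, the set $Q\setminus\cF$ lies in a fixed disc $D_N$, the set $\cF$ contains $\{|y_2|>N\}$ if $N$ is large, and $D_{r_0}$ contains $\{|y|<\eta_0/2\}$. Let $0<\eta<\eta_0/2$ and $\eta\le|y|\le N$. Proposition \ref{prop:path} gives a path $\gamma$ from $y$ to the corresponding open target, of action at most $\ep/10$ or $V+\ep/10$. Let $\dot\psi=\dot\gamma-b(\gamma)$, so that $I(\psi)=\cA(\gamma)$. Suppose that $Y$ starts within $\delta$ of $y$, and that the increments of $\nn$ stay within $\delta$ of $\psi$. If $\delta=\delta(y)$ is small, then \eqref{eq:Y} and Gronwall's inequality show that $Y$ stays close to $\gamma$ and reaches the target. We cover the annulus $\eta\le|y|\le N$ by finitely many such neighborhoods. By \eqref{eq:Sch} and $\bar a\le\al+R_1$, the target is reached from the annulus in a bounded time with probability at least $\mu e^{\ep\al/4}$.

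It remains to consider case (ii) with $|x|<r:=\eta\sqrt{\bar a}$. By convexity,
\[
|Z(s+1)|\ge\int_s^{s+1}\f Z{|Z|}\cdot dZ=\int_s^{s+1}\f Z{|Z|}\cdot\mathbf b\,dt+\sqrt2\,\zeta,
\]
where $\zeta$ is a standard Gaussian variable by L\'evy's theorem. In $D_r$ the last integrand is at least $-(\la+1)r$, because $x\cdot v^G=0$. So $Z$ reaches $\pa D_r$ within one unit of time with probability at least $\bP(\sqrt2\,\zeta\ge(\la+2)r)\ge e^{-C\eta^2\al}$. We choose $C\eta^2\le\ep/4$ and use the strong Markov property.

{\bf Step 2.} Let $J=\lceil2\al/\mu\rceil$. By the Markov property at the times $s+jT_2$ and Lemma \ref{lem:far}, the target is missed during $[s,s+JT_2]$ with probability at most
\[
(1-\mu)^J+2Je^{-(V+3)\al}\le e^{-\al}.
\]
Since $JT_2\le e^{\ep\al/2}/\mu$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:stay}
Let $0<\ep<V$, and suppose that $|a-\al|\le2$. For $\al$ large and $2\al\le t\le e^{(V-\ep)\al}$, the process $Z$ visits $D_{r_0}$ during $[t-2\al,t-\al]$ with probability at least $1-\varpi$.
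\end{lemma}

\begin{proof}
We take $\bar a=\al$. Let $\eta\le\eta_0$ and the duration $T_3$ be given by statement 2 of Proposition \ref{prop:path}, with $\ep/3$ in place of $\ep$. Let $\tilde b$ be a globally Lipschitz field equal to $b$ for $|y|\ge\eta/2$, and let $\delta>0$ be small. By \eqref{eq:Z}, \eqref{eq:Sch} and a union bound, the following holds outside an event of probability at most $Ce^{-0.19\eta^2\al}+2e^{-\ep\al/3}\le\varpi$. We have $|Y(0)|\le\eta$, and for each integer $0\le j\le t$ there is $\psi_j$ on $[j,j+1+T_3]$ with
\[
I(\psi_j)\le V-\ep/3,\qquad\|\nn-\nn(j)-\psi_j\|_{L^\infty(j,j+1+T_3)}<\delta.
\]
Suppose that this holds and that $Y$ avoids $D_\eta$ during $[t-2\al,t-\al]$. Let $s$ be the last time before $t-2\al$ with $|Y(s)|=\eta$, and let $j=\lfloor s\rfloor$. Then $|Y|\ge\eta$ on $[s,s+T_3]$. On this interval we solve $\dot\gamma=\tilde b(\gamma)+\dot\psi_j$ with $\gamma(s)=Y(s)$. By \eqref{eq:Y} and Gronwall's inequality,
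\[
|\gamma-Y|\le(2\delta+o(1))e^{T_3\mathrm{Lip}(\tilde b)}\le\eta/2
\]
if $\delta$ was chosen small enough. So $|\gamma|\ge\eta/2$ and $\cA(\gamma)\le V-\ep/3$. This contradicts the choice of $T_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:out}]
We first show that, for all $t\ge0$,
\begin{equation}\label{eq:mid}
\bP\big(|Z(t)|>R,\ |Z_2(t)|\le5\ell\big)\le2\varpi.
\end{equation}
For $t\le T_1$ this follows from Lemma \ref{lem:near}. For $t>T_1$, Lemma \ref{lem:hit}(i) shows that $Z$ visits $D_{r_0}\cup\cF$ during $[t-T_1,t-T_1/2]$ with probability at least $1-e^{-\al}$. We apply Lemma \ref{lem:near} or Lemma \ref{lem:far} at the first such visit. This gives the bound $\varpi+3e^{-\al}\le2\varpi$.

For statement 1, fix $c\in\R$ and put $d(s)=e^{-\beta(T-s)}c-z_2(s)$. If $|d(T)|\le3\ell$, then the mass of $\rho^{\rm out}$ in $\{|x_2-c|\le\ell\}$ is at most $2m\varpi$ by \eqref{eq:mid}. Otherwise, we choose $s\in[0,T]$ with $|d(s)|=3\ell$. If there is no such time, we take $s=0$, and then $|d(0)|>3\ell$. By \eqref{eq:strip},
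\[
\int_{|x_2-c|\le\ell}\rho(T)\,dx\le m\,\bP\big(|Z_2(s)-d(s)|\le2\ell\big)+me^{-\al}.
\]
The event on the right implies $\ell\le|Z_2(s)|\le5\ell$ in the first case, and $|Z(0)|>\ell$ in the second. Its probability is at most $2\varpi$ in both cases. Since $m(2\varpi+e^{-\al})\le e^{-R^2/6}$, statement 1 follows.

For statement 2, it suffices to show that $\bP(|Z(T)|>R)\le2\varpi$. If $T\le2\al$, this follows from Lemma \ref{lem:near}. If $T>2\al$, we use Lemma \ref{lem:stay}, and apply Lemma \ref{lem:near} at the first visit to $D_{r_0}$ after the time $T-2\al$.

For statement 3, Lemma \ref{lem:hit}(ii) with $\ep/2$ shows that $Z$ visits $\cF$ before the time $T-\al^2$ with probability at least $1-e^{-\al}$. By Lemma \ref{lem:far}, $m\,\bP(|Z(T)|\le R)\le3me^{-\al}\le1$.
\end{proof}

\section{Enhanced dissipation in the core}

\subsection{Space-time estimates}
We write $v^f=K*f$ and
\[
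L=\Delta+\f x2\cdot\na+1,\qquad\Lambda f=v^G\cdot\na f+v^f\cdot\na G,\qquad\st=\f\la2\na^\perp(x_1x_2)=\f\la2(-x_1,x_2).
\]
Then \eqref{eq:NS} reads $\pa_t\om+(u+\st)\cdot\na\om=L\om$.

Let $\cX=L^2(\R^2,G^{-1}dx)$, with the norm $\|\cdot\|$ and the inner product $\langle\cdot,\cdot\rangle$. The operator $L$ is self-adjoint in $\cX$, and $\Lambda$ is skew-symmetric \cite{GW1}. For $f$ of zero integral, we put
\[
\|f\|_1^2=\langle-Lf,f\rangle=\int G|\na(f/G)|^2dx.
\]
We denote by $\cX^1$ the corresponding space, and by $\cX^{-1}$ its dual, with the norm $\|\cdot\|_{-1}$. Since $-L$ is conjugate to a harmonic oscillator, we have (see \cite[section 2]{GW2})
\begin{equation}\label{eq:osc}
\|f\|^2\le2\|f\|_1^2,\qquad\||x|f\|+\|\na f\|+\|\Lambda f\|\le C\|f\|_1,\qquad\|v^f\|_{L^4}\le C\|f\|.
\end{equation}
An integration by parts gives $\|\na\cdot F\|_{-1}\le\|F\|$.

The kernel of $\Lambda$ is spanned by the radial functions and $\pa_1G,\pa_2G$ \cite{Ma2}. Let $\Pi$ be the orthogonal projection onto $(\ker\Lambda)^\perp$. It commutes with $L$ and $\Lambda$.

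\begin{theorem}[Li, Wei and Zhang \cite{LWZ}]\label{thm:LWZ}
There is $C$ such that, for all large $a$,
\[
\sup_{\mu\in\R}\big\|(L-a\Lambda-i\mu)^{-1}\big\|_{(\ker\Lambda)^\perp\to(\ker\Lambda)^\perp}\le Ca^{-1/3}.
\]
\end{theorem}

This is where the wave operator enters our proof. The nonlocal part of $\Lambda$ is not a perturbation, and in the first angular mode it even creates a kernel. With $v^G=\Omega(r)x^\perp$, the operator
\[
f(r)\longmapsto f(r)+\f{G}{2r^2\Omega'(r)}\int_0^rs^2f(s)\,ds
\]
of \cite{LWZ} removes this kernel, and conjugates $L-a\Lambda$ in that mode to the local operator $L-av^G\cdot\na$ with an additional absorbing potential.

We use the theorem in the following form. Here $\bar f$ is the angular average of $f$, and $f_{\neq}=f-\bar f$.

\begin{lemma}\label{lem:st}
Let $f\in C([s,t];\cX)\cap L^2(s,t;\cX^1)$ solve $\pa_tf-Lf+a\Lambda f=F$, with $a$ large. Then, with all norms taken over $(s,t)$,
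\[
\|f_{\neq}\|_{L^2\cX}\le Ca^{-1/6}\big(\|f(s)\|+\|F\|_{L^2\cX^{-1}}\big)+C\Big\|\int xf\,dx\Big\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Since $\langle f,\pa_iG\rangle=-\f12\int x_if\,dx$, the last term controls $f_{\neq}-\Pi f$. Let $\phi=\Pi\phi\in L^2\cX$, and let $g$ solve $-\pa_tg-Lg-a\Lambda g=\phi$ with $g(t)=0$. We extend $\phi$ by zero to all earlier times. The semigroup decays exponentially on $(\ker\Lambda)^\perp$ by \eqref{eq:osc}, so we may take the Fourier transform in time. Plancherel's theorem and the adjoint of the bound in Theorem \ref{thm:LWZ} give $\|g\|_{L^2\cX}\le Ca^{-1/3}\|\phi\|_{L^2\cX}$. The energy identity then gives
\[
\f12\|g(s)\|^2+\|g\|_{L^2\cX^1}^2=\int_s^t\langle\phi,g\rangle\,d\tau\le Ca^{-1/3}\|\phi\|_{L^2\cX}^2.
\]
The bound for $\Pi f$ follows from $\int_s^t\langle f,\phi\rangle\,d\tau=\langle f(s),g(s)\rangle+\int_s^t\langle F,g\rangle\,d\tau$.
\end{proof}

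We also recall the correction $w_\infty$ in \eqref{eq:MKO}. It was found in \cite{MKO} and constructed in \cite[Proposition 3.1]{GW2}. It is a smooth solution of
\begin{equation}\label{eq:winf}
\Lambda w_\infty=\tfrac12(x_1\pa_1-x_2\pa_2)G,\qquad\text{that is,}\qquad\la\Lambda w_\infty+\st\cdot\na G=0.
\end{equation}
In polar coordinates it has the form $\f{r^2/4}{e^{r^2/4}-1}(\varphi(r)-\f{r^2}4)\sin2\vartheta$, where $\varphi$ and its derivatives decay at infinity. In particular, $w_\infty$ is odd in $x_1$ and in $x_2$, and each of its derivatives is bounded by a polynomial times $G$. We put $v_\infty=K*w_\infty$.

\subsection{Nonlinear estimates on a unit time interval}
Given an integer $n\ge0$ and a point $z_n$, we define
\begin{equation}\label{eq:fn}
a_n=\int_{D_R}\om(n,x+z_n)\,dx,\qquad f_n=\one_{D_R}\om(n,\cdot+z_n)-a_nG-\la w_\infty,
\end{equation}
and $g_n=\one_{|x|>R}\,\om(n,\cdot+z_n)$. Thus $\int f_n\,dx=0$ and $a_n\le m$.

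\begin{proposition}\label{prop:core}
Assume that
\begin{equation}\label{eq:hyp}
a_n\ge\kappa\al,\qquad\|f_n\|\le\al^\sigma\log\al,\qquad\Big|\int xf_n\,dx\Big|\le\al^{-3},\qquad[g_n]\le e^{-R^2/6}.
\end{equation}
Let $\bar z(t)=e^{-(t-n)B}z_n$. Then, for $n\le t\le n+1$,
\begin{align}
&\|u(t,\cdot+\bar z(t))-a_nv^G\|_{L^\infty}\le R_1,\label{eq:c1}\\
&\|\om(t,\cdot+\bar z(t))-a_nG-\la w_\infty\|_{L^1}\le C\|f_n\|+C\al^{-1/12}+\|g_n\|_{L^1}.\label{eq:c2}
\end{align}
Moreover, there is $h_n$ with $|h_n|\le C\al^{-4}$ such that, for $z_{n+1}=\bar z(n+1)+h_n$,
\begin{equation}\label{eq:c3}
\|f_{n+1}\|\le\f9{10}\|f_n\|+C\al^{-1/12},\qquad|a_{n+1}-a_n|+\Big|\int xf_{n+1}\,dx\Big|\le\al^{-3}.
\end{equation}
\end{proposition}

\begin{proof}
The function $\om(t,x+\bar z(t))$ solves \eqref{eq:NS} and satisfies the same bounds as $\om$ in $L^1\cap L^\infty$. So we may assume that $n=0$ and $z_n=0$, and still use \eqref{eq:Nash} and Lemma \ref{lem:strip}. We write $a=a_n$ and $g=g_n$.

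{\bf Step 1.} Truncation of the strain.

Let $\chi$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and let
\[
\st_R=\f\la2\na^\perp\big(x_1x_2\chi(|x|/R)\big).
\]
This field is divergence free, $|\st_R|\le CR$, and $|\st-\st_R|\le C|x|\one_{|x|\ge2R}$. We define $w$ and $f$ by
\[
\pa_tw+(u+\st_R)\cdot\na w=Lw,\qquad w(0)=\one_{D_R}\om(0),\qquad w=aG+\la w_\infty+f.
\]
Since $u+\st_R$ is bounded and divergence free, we have $f\in C([0,1];\cX)\cap L^2(0,1;\cX^1)$ and $\|w\|_{L^1\cap L^\infty}\le C\al$. Also $f(0)=f_n$. By Duhamel's formula,
\begin{equation}\label{eq:diff}
\om(t)-w(t)=S(t,0)g+d(t),\qquad d(t)=-\int_0^tS(t,s)\big((\st-\st_R)\cdot\na w(s)\big)ds.
\end{equation}
Both $S(t,0)g$ and $d(t)$ are $O(\al)$ in $L^1\cap L^\infty$. We put $q=K*(\om-w)$. Then $u-av^G=\la v_\infty+v^f+q$, and \eqref{eq:BS} gives
\begin{equation}\label{eq:vel}
\|u-av^G\|_{L^\infty}\le C+C\sqrt{\log\al}\,\|f\|+\|q\|_{L^\infty}.
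\end{equation}
At $t=0$ we have $q=K*g$, so the right side is at most $R_1/2$ by \eqref{eq:hyp} and \eqref{eq:BS}. The map $t\mapsto u(t)$ is continuous into $L^\infty$. Let $[0,t_*]\subset[0,1]$ be the largest interval on which
\begin{equation}\label{eq:boot}
\|u(t)-av^G\|_{L^\infty}\le R_1,\qquad\|f\|_{L^2(0,t;\cX^1)}\le\al.
\end{equation}
In Steps 2 and 3 we work on this interval.

{\bf Step 2.} The exterior velocity and the first moment.

By \eqref{eq:boot}, $\|\na w\|_{L^2\cX}\le C\al$. The function $|x|G^{1/2}\one_{|x|\ge2R}$ is $O(e^{-R^2/3})$ in $L^2\cap L^\infty$. Hence \eqref{eq:Nash} gives
\begin{equation}\label{eq:d}
\|d(t)\|_{L^1\cap L^2}\le C\al e^{-R^2/3}.
\end{equation}
By Lemma \ref{lem:strip}, $[S(t,0)g]$ is negligible. Applying \eqref{eq:BS} to the two terms in \eqref{eq:diff}, we get
\begin{equation}\label{eq:q}
\|q(t)\|_{L^\infty}\le C\al^{-4}.
\end{equation}
Since $K$ is odd, $\int(K*w)w\,dx=0$. Therefore
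\[
\f d{dt}\int xw\,dx=-B\int xw\,dx+\int(q+\st_R-\st)w\,dx.
\]
The last term is $O(\al^{-3})$ in $L^1(0,t_*)$, by \eqref{eq:q} and $\|w\|_{L^2\cX}\le C\al$. As $\int xw\,dx=\int xf\,dx$, we obtain
\begin{equation}\label{eq:mom}
\Big|\int xf(t)\,dx\Big|\le C\al^{-3}.
\end{equation}

{\bf Step 3.} The energy estimate.

Let $e=u-av^G+\st_R$. It is divergence free, and $\|e\|_{L^\infty}\le CR$. Using $LG=0$, $v^G\cdot\na G=0$ and \eqref{eq:winf}, we find
\begin{equation}\label{eq:f}
\pa_tf-Lf+a\Lambda f=-e\cdot\na f-\la v^f\cdot\na w_\infty+F_1+F_2,
\end{equation}
where
\[
F_1=\la Lw_\infty-\la(\la v_\infty+\st)\cdot\na w_\infty,\qquad F_2=-(q+\st_R-\st)\cdot\na(aG+\la w_\infty).
\]
We have $\|F_1\|\le C$, and $\|F_2\|\le C\al^{-3}$ by \eqref{eq:q}. For $0\le s\le t\le t_*$, we put
\[
A_1=\|f\|_{L^2(s,t;\cX^1)},\qquad A_2=\|f_{\neq}\|_{L^2(s,t;\cX)}.
\]
By \eqref{eq:osc}, the right side of \eqref{eq:f} is at most $C(R\|f\|_1+1)$ in $\cX^{-1}$. So Lemma \ref{lem:st} and \eqref{eq:mom} give
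\begin{equation}\label{eq:A2}
A_2\le C\al^{-1/6}\big(\|f(s)\|+RA_1+1\big).
\end{equation}

Next, we check that each large term in the energy identity contains $f_{\neq}$. Since $e$ is divergence free, $e\cdot x$ has zero average on every circle centered at the origin. Hence
\[
|\langle e\cdot\na f,f\rangle|=\f14\Big|\int(e\cdot x)(f^2-\bar f^2)G^{-1}dx\Big|\le CR\|f\|_1\|f_{\neq}\|.
\]
The bilinear form $\langle v^f\cdot\na w_\infty,f'\rangle$ is bounded on $\cX\times\cX$, and it vanishes when $f$ and $f'$ are both radial. So $|\langle v^f\cdot\na w_\infty,f\rangle|\le C\|f\|\|f_{\neq}\|$. The function $F_1$ is odd in $x_2$, so $|\langle F_1,f\rangle|\le C\|f_{\neq}\|$. Together with \eqref{eq:A2}, this gives
\begin{align*}
\f12\|f(t)\|^2+A_1^2&\le\f12\|f(s)\|^2+C(RA_1+1)A_2+C\al^{-3}A_1\\
&\le\f12\|f(s)\|^2+C\al^{-1/6}\big(\|f(s)\|^2+R^2A_1^2+1\big).
\end{align*}
Since $R^2\al^{-1/6}\to0$, we conclude that
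\begin{equation}\label{eq:en}
\|f(t)\|^2+\int_s^t\|f\|_1^2\,d\tau\le(1+C\al^{-1/6})\|f(s)\|^2+C\al^{-1/6}.
\end{equation}
With $s=0$, this bound, \eqref{eq:vel} and \eqref{eq:q} improve both inequalities in \eqref{eq:boot} by a factor $2$. So $t_*=1$, and \eqref{eq:c1} holds. The estimate \eqref{eq:c2} follows from \eqref{eq:diff}, \eqref{eq:d} and \eqref{eq:en}.

By \eqref{eq:en} with $t=1$ and \eqref{eq:osc}, we have $\|f(s)\|_1^2\ge(\f12-o(1))\|f(1)\|^2-C\al^{-1/6}$ for all $s\in[0,1]$. We insert this in \eqref{eq:en} with $(s,t)=(0,1)$. Since $\sqrt{2/3}<5/6$, we get
\begin{equation}\label{eq:contr}
\|f(1)\|\le\f56\|f_n\|+C\al^{-1/12}.
\end{equation}

{\bf Step 4.} The new center and circulation.

We split $g=g'+g''$ with $g'=g\one_{|x_2|\le2\ell}$. By \eqref{eq:Nash}, $\|S(1,0)g'\|_{L^\infty}\le Ce^{-R^2/6}$. By \eqref{eq:strip}, the mass of $S(1,0)g''$ in $\{|x_2|\le\ell\}$ is at most $C\al e^{-\al}$, and this function is bounded by $C\al$. With \eqref{eq:d}, we obtain
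\begin{equation}\label{eq:back}
\|\one_{D_{R+1}}(\om-w)(1)\|\le CRe^{(R+1)^2/8}e^{-R^2/6},
\end{equation}
which is negligible.

Let $h=h_n=a^{-1}\int xw(1)\,dx$. Then $|h|\le C\al^{-4}$ by \eqref{eq:mom}. For every function $\phi$,
\begin{equation}\label{eq:shift}
\|\one_{D_R}\phi(\cdot+h)\|\le e^{R|h|}\|\one_{D_{R+1}}\phi\|.
\end{equation}
The function $w(1,\cdot+h)$ has the integral $a$ and zero first moments. The contribution of $\{|x|>R\}$ to these integrals is negligible, because $\|w(1)\|\le C\al$. By \eqref{eq:back} and \eqref{eq:shift}, both $a_{n+1}-a$ and $\int xf_{n+1}\,dx$ are negligible. Finally,
\[
\|\one_{D_R}(aG+\la w_\infty)(\cdot+h)-aG-\la w_\infty\|\le C\al^{-3}.
\]
Hence $\|f_{n+1}\|\le e^{R|h|}\|f(1)\|+C\al^{-3}$, and \eqref{eq:c3} follows from \eqref{eq:contr}.
\end{proof}

\section{The lifetime of the vortex}

This section contains the proof of Theorem \ref{thm:life}. We may assume that $\ep<\min\{V,1\}$.

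{\bf Step 1.} The iteration.

Let $z_0=\al^{-1}\int x\om_0\,dx$, and define $a_0,f_0$ by \eqref{eq:fn}. By \eqref{eq:data}, $|z_0|\le C\al^{\sigma-1}$ and $\|f_0\|\le C\al^\sigma$, while $a_0-\al$ and $\int xf_0\,dx$ are negligible. Statement 1 of Proposition \ref{prop:out} with $T=0$ gives $[g_0]\le e^{-R^2/6}$. So \eqref{eq:hyp} holds for $n=0$.

Suppose that \eqref{eq:hyp} holds at the times $0,\dots,n$, the centers being chosen by Proposition \ref{prop:core}. For $j\le n$ and $j\le t\le j+1$, we put
\[
z(t)=e^{-(t-j)B}z_j+(t-j)h_j,\qquad a(t)=a_j+(t-j)(a_{j+1}-a_j).
\]
These functions are continuous, with $z(j)=z_j$ and $\kappa\al-1\le a\le m$. We have $|\dot a|\le\al^{-3}$ and $|\dot z+Bz|\le C\al^{-4}$. Since $v^G$ is bounded and Lipschitz, \eqref{eq:c1} gives $\|p\|_{L^\infty}\le R_1+C\al^{-3}$. Thus $(a,z)$ is admissible on $[0,n+1]$, and Proposition \ref{prop:out} gives $[g_{n+1}]\le e^{-R^2/6}$. By \eqref{eq:c3},
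\begin{equation}\label{eq:decay}
\|f_j\|\le C\big(\al^\sigma e^{-j/10}+\al^{-1/12}\big),\qquad j\le n+1.
\end{equation}
So the last three conditions of \eqref{eq:hyp} hold at the time $n+1$. The construction therefore continues up to and including the first index $n_*\le\infty$ for which $a_{n_*}<\kappa\al$.

{\bf Step 2.} Survival.

We take $\kappa=\f12$. We claim that, for $n\le e^{(V-\ep)\al}$,
\begin{equation}\label{eq:keep}
n<n_*,\qquad|a_n-\al|\le\|g_n\|_{L^1}\le e^{-R^2/6}.
\end{equation}
The inequality $|a_n-\al|\le\|g_n\|_{L^1}$ follows from the conservation of circulation. If \eqref{eq:keep} holds for all smaller indices, then $|a-\al|\le2$ on $[0,n]$ by \eqref{eq:c3}. Statement 2 of Proposition \ref{prop:out} then gives \eqref{eq:keep} for the index $n$, which proves the claim.

Statement 1 of the theorem now follows from \eqref{eq:c1}, \eqref{eq:c2}, \eqref{eq:decay} and \eqref{eq:keep}, with $n=\lfloor t\rfloor$. Replacing $\bar z(t)$ by $z(t)$ changes both bounds by $O(\al^{-3})$.

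{\bf Step 3.} Destruction.

Let $\kappa$ be small, and let $n=\lceil e^{(V+\ep/2)\al}\rceil$. If $n<n_*$, then statement 3 of Proposition \ref{prop:out} gives $a_n\le1$, which contradicts $a_n\ge\kappa\al$. So $n_*\le n\le e^{(V+\ep)\al}$. At the time $n_*$, we have $0<a_{n_*}<\kappa\al$ and
\[
[\om(n_*)]\le a_{n_*}+\la\|w_\infty\|_{L^1}+\|f_{n_*}\|+[g_{n_*}]\le2\kappa\al.
\]
By Lemma \ref{lem:strip} and \eqref{eq:rough}, for all $t\ge n_*$,
\[
[\om(t)]\le5\kappa\al,\qquad\|u(t)\|_{L^\infty}\le C\sqrt\kappa\,\al+C\al^{-4},
\]
where $C$ does not depend on $\kappa$. Choosing $\kappa$ small in terms of $\ep$, we obtain statement 2. \qed

\section{The limit of strong strain}

In this section we prove Theorem \ref{thm:limit}. The method is averaging along closed streamlines, as in \cite[Chapter 8]{FW}. The constants no longer depend on $\la$.

{\bf Step 1.} The cat's eye.

We use the complex variable $\xi=\sqrt{\pi\la}\,e^{i\pi/4}(y_1+iy_2)$. Then
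\[
\pi\la\,\cA=\f14\int|\dot\xi-b_\la(\xi)|^2dt,\qquad b_\la=\f\la2\na^\perp H-\f\xi2,\qquad H(\xi)=\log\big|\xi e^{-\xi^2/2}\big|.
\]
We call $\pi\la\cA$ the cost of a path. We have $|\na H|=|1-\xi^2|/|\xi|$. The critical points of $H$ are the nondegenerate saddles $\pm1$, where $H=-\f12$.

By Lagrange's formula, the local inverse of $\zeta=\xi e^{-\xi^2/2}$ is
\[
\xi(\zeta)=\sum_{j\ge0}b_j\zeta^{2j+1}.
\]
By Stirling's formula, $b_je^{-j}\le C(1+j)^{-3/2}$. So the series converges in the disc $|\zeta|<e^{-1/2}$, where it is injective because it has a left inverse. Its coefficients are positive, so $|\xi(\zeta)|\le\xi(|\zeta|)<1$. In particular, the image of the disc does not meet $\cE$, on which $|\xi|^2\ge\pi\la/\beta>1$.

For $s<-\f12$, let $\Gamma_s$ be the image of the circle $|\zeta|=e^s$. It is a closed orbit of $\na^\perp H$, on which $H=s$. It encloses the area
\[
A(s)=\pi\sum_{j\ge0}(2j+1)b_j^2e^{2(2j+1)s}.
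\]
We put
\[
\Theta(s)=\f1{2\pi}\int_{-\infty}^sA(s')\,ds'=\f14\sum_{j\ge0}b_j^2e^{2(2j+1)s}.
\]
We have to show that $\pi\la V(\la)\to\Theta(-\f12)$.

{\bf Step 2.} Averaging.

Fix $s_1<-1<s_2<-\f12$ and $\theta>0$ with $\theta\ne1$. Let $\mathcal C$ be the closed annulus between $\Gamma_{s_1-1}$ and $\Gamma_{s_2}$. We put $U=\theta\,\Theta(H)$ and $k=|\na U|^2-\f12\xi\cdot\na U$. The fluxes of $\na H$ and $\xi$ through $\Gamma_s$ are $2\pi$ and $2A(s)$. Hence
\[
\oint_{\Gamma_s}k\,\f{dl}{|\na H|}=2\pi\theta^2\Theta'(s)^2-\theta\,\Theta'(s)A(s)=2\pi\theta(\theta-1)\Theta'(s)^2.
\]
So the time average $\bar k$ of $k$ along the orbits has the sign of $\theta-1$, and it is bounded away from zero on $\mathcal C$. Integrating along the orbits, we find a smooth function $U_1$ on $\mathcal C$ with $\na^\perp H\cdot\na U_1=\bar k-k$. Then $U_\la=U+\f2\la U_1$ satisfies
\begin{equation}\label{eq:HJ}
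b_\la\cdot\na U_\la+|\na U_\la|^2=\bar k+O(\la^{-1})\qquad\text{on }\mathcal C.
\end{equation}

{\bf Step 3.} The lower bound.

Let $\theta<1$. For small $\eta$, every path in the definition of $V_\eta$ contains a piece in $\mathcal C$ which goes from $\Gamma_{s_1}$ to $\Gamma_{s_2}$. By \eqref{eq:HJ} and the proof of \eqref{eq:sub}, its cost is at least $\theta(\Theta(s_2)-\Theta(s_1))-O(\la^{-1})$. We let $\la\to\infty$, and then $\theta\to1$, $s_1\to-\infty$ and $s_2\to-\f12$. This gives $\liminf\pi\la V\ge\Theta(-\f12)$.

{\bf Step 4.} The upper bound.

Let $\theta>1$. We construct a path in four pieces.

First, starting arbitrarily close to the origin, we solve $\dot\xi=\f\la2\na^\perp H+\na H/|\na H|^2$ until we reach $\Gamma_{s_1}$. Here $\dot H=1$ and $|\dot\xi-b_\la|\le C|\xi|\le Ce^H$. The cost is at most $Ce^{2s_1}$.

Second, we solve $\dot\xi=b_\la+2\na U_\la$. By \eqref{eq:HJ}, for large $\la$,
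\[
\f d{dt}U_\la\ge|\na U_\la|^2+\f12\min_{\mathcal C}\bar k=\f14|\dot\xi-b_\la|^2+\f12\min_{\mathcal C}\bar k.
\]
So the path leaves $\mathcal C$ in finite time. Since $U_\la=U+O(\la^{-1})$ increases, it leaves through $\Gamma_{s_2}$. The cost is at most $\theta\,\Theta(s_2)+O(\la^{-1})$.

Third, we solve $\dot\xi=\f\la2\na^\perp H+\na H/|\na H|$ until we reach $\Gamma_{s_3}$, where $s_3=-\f12-\la^{-2}$. The cost per unit time is at most $1$. Since the saddles are nondegenerate, $\dot H=|\na H|\ge c(-\f12-H)^{1/2}$. So the cost is at most $C(-\f12-s_2)^{1/2}$.

Fourth, we follow $\f\la2\na^\perp H$ along $\Gamma_{s_3}$ to the positive real axis, where $|\xi-1|\le C/\la$. The period of this motion is $\f2\la A'(s_3)\le C\la^{-1}\log\la$, and the cost per unit time is at most $1$. By the implicit function theorem, $b_\la$ has a zero within $C/\la$ of the point $1$. We reach it along a segment in the time $1/\la$, at a cost $O(\la^{-1})$. From a zero of the field, the set $\cE$ is reached at an arbitrarily small cost, by the proof of Lemma \ref{lem:phase}.

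Adding the four costs, we obtain
\[
\limsup_{\la\to\infty}\pi\la V(\la)\le Ce^{2s_1}+\theta\,\Theta(s_2)+C\big(-\tfrac12-s_2\big)^{1/2},
\]
with an absolute constant $C$. We let $\theta\to1$, $s_1\to-\infty$ and $s_2\to-\f12$. Together with Step 3, this proves Theorem \ref{thm:limit}. \qed

\end{document}
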